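# An Optimal Two-Sample Test for Covariance Matrices in High Dimensions: U-Statistics and Leading Eigenvalues from One Non-Hermitian Matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the exact threshold, in operator norm, for detecting a difference between two unknown covariance matrices when the dimension is proportional to the sample sizes. The threshold is $\tau\sim(\operatorname{tr}\Sigma_1^2/n_1+\operatorname{tr}\Sigma_2^2/n_2)^{1/2}$. It is attained by one non-Hermitian matrix, the Gram matrix of the pooled data with its diagonal removed and its rows signed by sample. If $\Sigma_1-\Sigma_2$ has nuclear norm $o(p)$, the eigenvalues of this matrix outside the disc of radius $\tau$ estimate those of $\Sigma_1-\Sigma_2$ consistently, with no bias correction. Below the threshold, its log-determinant satisfies a functional central limit theorem whose limit depends neither on the common covariance matrix nor on the kurtosis. The resulting tests need no spike, sparsity or normality assumption. For Gaussian data, and under a bound on the effective rank, they attain the exact minimax power against differences of fixed rank, even among tests that know the pooled covariance matrix.

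AMS subject classification: 60B20, 62C20, 62H15

Keywords and phrases: Covariance matrices, detection threshold, high-dimensional statistics, non-Hermitian random matrices, power envelope.

## 1 Introduction

Whether two populations share a covariance matrix is one of the oldest questions of multivariate analysis. When the dimension $p$ is of the order of the sample sizes, two kinds of tests are common. The first kind estimates the squared Frobenius norm of the difference by a U-statistic (Li and Chen, 2012). In the one-sample problem, such tests are rate optimal (Cai and Ma, 2013) and locally optimal against dense alternatives (Hansen et al., 2026). The second kind uses extreme eigenvalues (Zhu et al., 2017; Zhang et al., 2022; Beisson et al., 2024). These undergo a phase transition (Baik et al., 2005), and their bias depends on the whole population spectrum.

Exact limits on power are known in structured models. Onatski et al. (2013, 2014) treat one sample with a spherical null, and Dobriban (2017) optimizes over linear spectral statistics when the null spectrum is known. Johnstone and Onatski (2020) treat rank-one alternatives for tests based on the eigenvalues of a Fisher matrix, which requires an invertible sample covariance matrix.

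**Problem formulation.** We observe two independent samples of sizes $n_1,n_2$, with covariance matrices $\Sigma_1,\Sigma_2$. With $\Delta=\Sigma_1-\Sigma_2$, we test
$$\mathsf H_0:\Delta=0\quad\text{vs.}\quad \mathsf H_1:\Delta\ne0 .$$
Lam, Dörnemann and Dette (2025) combine the Li–Chen statistic with the differences between the leading eigenvalues of the two sample covariance matrices, in order to detect both dense and low-rank alternatives. Their test assumes that both populations have supercritical spikes. Its eigenvalue component compares the spectra of $\Sigma_1$ and $\Sigma_2$, which can coincide even when $\Delta$ is large.

The underlying questions remain. How small a difference can be detected when the two covariance matrices are otherwise arbitrary and unknown? Which test detects it? Can the leading eigenvalues of $\Delta$ itself be recovered?

**Main contributions.** We answer these questions with a single matrix $A$, defined in (2.1).

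1. Outside the disc of radius $\tau$, the eigenvalues of $A$ match those of $\Delta$, with multiplicity (Theorem 2.1).
2. The function $\log\det(I-zA/\tau)$ has a pivotal Gaussian limit (Theorem 2.2). Its quadratic coefficient is a statistic of Li–Chen type.
3. For every $\gamma>1$, one test is uniformly consistent against all alternatives with $\|\Delta\|\ge\gamma\tau$. For $\gamma<1$, no test is (Corollary 2.2).
4. Below the threshold, we compute the minimax power and attain it without knowing the covariance matrices (Theorem 2.3).

The form of $A$ has precedents. Asymmetry removes eigenvalue bias for non-backtracking matrices (Bordenave et al., 2018) and in matrix denoising (Chen et al., 2021; Bao et al., 2025). The closest relative is the linearized message-passing operator of Maillard et al. (2022). For Gaussian multi-index models with identity covariance, Defilippis et al. (2025, Conjecture 3.5) conjecture that its spectrum consists of a disc and outliers. Hermitian counterparts are analyzed by Zhang et al. (2025) and Krzakala et al. (2026). Traces of powers of $A$ are related to the cycle statistics of Kong and Valiant (2017), and Theorem 2.2 is analogous to a result of Bordenave et al. (2022) for matrices with independent entries. To our knowledge, none of the four results above was known for two samples with arbitrary unknown covariance.

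**Outline.** Section 2 defines the tests and states the results. Section 3 compares their limiting power with that of earlier tests. Section 4 contains the proofs, and the Appendix collects background results and elementary estimates.

## 2 Testing the equality of arbitrary covariance matrices

We write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$ for the operator, Frobenius and nuclear norms, and $\rho(\cdot)$ for the spectral radius. The standard normal distribution function is $\Phi$, and $q_\alpha=\Phi^{-1}(1-\alpha)$ for $\alpha\in(0,1)$. Put $N=n_1+n_2$, $\nu_i=n_i-1$ and
$$\tau^2=\frac{\operatorname{tr}\Sigma_1^2}{\nu_1}+\frac{\operatorname{tr}\Sigma_2^2}{\nu_2}.$$

### 2.1 Methodology

**The signed Gram matrix.** Center each observation at the mean of its own sample. Let $Y$ be the $N\times p$ matrix whose rows $y_j^\top$ are the centered observations. Define
$$W=\nu_1^{-1}I_{n_1}\oplus(-\nu_2^{-1})I_{n_2},\qquad H=\bigoplus_{i=1,2}\big(I_{n_i}-n_i^{-1}\mathbf 1\mathbf 1^\top\big).$$
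The unbiased sample covariance matrices satisfy $S_1-S_2=Y^\top WY$, so their difference has the same nonzero eigenvalues as $WYY^\top$. We remove the contribution of the diagonal. Let $\hat D$ be diagonal, with $\hat D_{jj}=(n_i/\nu_i)\|y_j\|^2$ for $j$ in sample $i$, and set
$$A=W\big(YY^\top-H\hat DH\big).\tag{2.1}$$
Then $\operatorname{tr}A=0$. With $A_{11},A_{22}$ the diagonal blocks of $A$, we estimate $\tau^2$ by
$$\hat\tau^2=\|A_{11}\|_F^2/\nu_1+\|A_{22}\|_F^2/\nu_2 .$$

**Hybrid test.** We reject $\mathsf H_0$ if
$$\frac{\operatorname{tr}A^2+\hat\tau^2}{2\hat\tau^2}>q_\alpha\qquad\text{or}\qquad \rho(A)>\Big(1+\frac1{\log N}\Big)\hat\tau.\tag{2.2}$$
The second condition is asymptotically never met under $\mathsf H_0$, as in the power enhancement of Fan et al. (2015).

**Determinant test.** Fix nonzero numbers $\vartheta_1,\dots,\vartheta_r\in(-1,1)$. They are the eigenvalues of $\Delta/\tau$ at which the test is aimed. Put
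$$\vartheta_+=\sum_a\vartheta_a,\qquad \sigma_\vartheta^2=-\frac12\sum_{a,b=1}^r\log(1-\vartheta_a\vartheta_b),\qquad \beta(z)=z^2+\frac12\log(1-z^2),$$
$$\Lambda_\vartheta=\frac{\vartheta_+\operatorname{tr}(S_1-S_2)}{2\hat\tau}+\frac12\sum_{a=1}^r\Big\{\beta(\vartheta_a)-\log\big|\det(I-\vartheta_aA/\hat\tau)\big|\Big\}.$$
Let $\hat\omega^2=\hat v_1/n_1+\hat v_2/n_2$, where $\hat v_i$ is the empirical variance of the $\hat D_{jj}$ in sample $i$. We reject $\mathsf H_0$ if
$$\Lambda_\vartheta>q_\alpha\Big\{\sigma_\vartheta^2+\vartheta_+^2\Big(\frac{\hat\omega^2}{4\hat\tau^2}-\frac12\Big)\Big\}^{1/2}.\tag{2.3}$$

### 2.2 Theoretical results

**Assumptions.** Limits are taken as $N\to\infty$. Everything may depend on $N$ except the constants $C_0,C_1$.

**(A1)** $C_0^{-1}\le p/n_i\le C_0$ for $i=1,2$.

**(A2)** Sample $i$ consists of independent copies of $\mu_i+\Gamma_i\zeta^{(i)}$, where $\Gamma_i\in\mathbb R^{p\times p}$ and $\Gamma_i\Gamma_i^\top=\Sigma_i$. The coordinates of $\zeta^{(i)}$ are independent, with mean $0$, variance $1$ and eighth moments at most $C_1$.

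**(A3)** $\|\Sigma_i\|\le C_1$ and $\operatorname{tr}\Sigma_i^2\ge p/C_1$ for $i=1,2$.

**Remark 2.1.** These assumptions keep $\tau$ bounded away from $0$ and $\infty$. The matrices $\Sigma_i$ may be singular and need no limiting spectral distribution. The two samples may have different distributions under $\mathsf H_0$. Since the results hold along arbitrary sequences, they are uniform over the model.

Let $B(x,s)$ denote an open disc in $\mathbb C$, and put
$$\delta=\|\Delta\|_1/p+N^{-1/25}.$$

**Theorem 2.1.** *Assume (A1)–(A3) and $\|\Delta\|_1=o(p)$. Let $\varepsilon\to0$ with $\varepsilon\ge\delta^{1/30}$, and put*
$$\mathcal U=B(0,\tau+\varepsilon)\cup\bigcup_{a=1}^pB(\lambda_a(\Delta),\varepsilon).$$

*(a) With probability tending to one, all eigenvalues of $A$ lie in $\mathcal U$, and every connected component of $\mathcal U$ not containing $0$ contains as many eigenvalues of $A$ as of $\Delta$, counted with algebraic multiplicity.*

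*(b) For deterministic unit vectors $u,v$,*
$$\sup_{\lambda\notin\mathcal U}\big|u^\top Y^\top(\lambda-A)^{-1}WYv-u^\top\Delta(\lambda-\Delta)^{-1}v\big|=o_{\mathbb P}(1).$$

**Remark 2.2.** Suppose that $\Delta$ has a simple eigenvalue $\lambda$, with unit eigenvector $e$, at a fixed distance from $[-\tau,\tau]$ and from its other eigenvalues. By (a), $A$ has a simple eigenvalue $\lambda+o_{\mathbb P}(1)$. Let $\hat P$ be the corresponding spectral projection. Integrating (b) around $\lambda$ shows that $Y^\top\hat PWY$ consistently estimates each bilinear form of $\lambda ee^\top$. Neither estimator needs a correction for the spectra of $\Sigma_1$ and $\Sigma_2$.

The next theorem describes the fluctuations. Put $\omega^2=\sum_i n_i^{-1}\operatorname{Var}\|\Gamma_i\zeta^{(i)}\|^2$, and let $\xi_2,\xi_3,\dots$ be independent standard normal variables.

**Theorem 2.2.** *Assume (A1)–(A3) and $\|\Delta\|_1=O(1)$. Let $\varrho\in(0,1]$ satisfy $\limsup\varrho\|\Delta\|/\tau\le1$. Then*
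$$Z_N(z):=-\log\det\Big(I-\frac{zA}{\tau}\Big)+\beta(z)-\sum_{k\ge2}\frac{z^k\operatorname{tr}\Delta^k}{k\tau^k}\ \xrightarrow{\ \mathcal D\ }\ \sum_{k\ge2}\sqrt{\frac2k}\,\xi_kz^k$$
*in the topology of uniform convergence on compact subsets of $B(0,\varrho)$. The logarithm is the analytic branch vanishing at $0$. If $\omega\to\omega_\infty$, then jointly $\operatorname{tr}(S_1-S_2)-\operatorname{tr}\Delta$ converges to an independent $\mathcal N(0,\omega_\infty^2)$ variable.*

**Corollary 2.1.** *Assume (A1)–(A3).*

1. *Under $\mathsf H_0$, the rejection probabilities of (2.2) and (2.3) tend to $\alpha$.*
2. *If $\liminf\|\Delta\|/\tau>1$ or $\|\Delta\|_F\to\infty$, the power of (2.2) tends to one.*

We turn to optimality. Given $\Sigma$, put $\tau_\Sigma^2=(1/n_1+1/n_2)\operatorname{tr}\Sigma^2$. Let $\mathcal A(\Sigma,\vartheta)$ be the set of pairs of covariance matrices such that $(n_1\Sigma_1+n_2\Sigma_2)/N=\Sigma$ and the nonzero eigenvalues of $\Delta$ are $\tau_\Sigma\vartheta_1,\dots,\tau_\Sigma\vartheta_r$. On this set, $\tau=\tau_\Sigma+O(1/N)$.

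**Theorem 2.3.** *Let the samples be Gaussian. Assume (A1), and let $\Sigma$ satisfy the bounds in (A3).*

*(a) The power of (2.3) tends to $\Phi(\sigma_\vartheta-q_\alpha)$, uniformly on $\mathcal A(\Sigma,\vartheta)$.*

*(b) Suppose that*
$$\frac{(\operatorname{tr}\Sigma)^2}{\operatorname{tr}\Sigma^2}\le N\,\frac{\min(n_1,n_2)}{\max(n_1,n_2)}.\tag{2.4}$$
*Let $\phi_N$ be any tests, possibly depending on $\Sigma$, $\vartheta$ and the means, with $\limsup\mathbb E\phi_N\le\alpha$ at $\Sigma_1=\Sigma_2=\Sigma$. Then*
$$\limsup_{N\to\infty}\ \inf_{\mathcal A(\Sigma,\vartheta)}\mathbb E\phi_N\le\Phi(\sigma_\vartheta-q_\alpha).$$

The threshold is therefore sharp for all ratios $p/n_i$.

**Corollary 2.2.** *Assume (A1). Consider all models satisfying (A2) and (A3), with $C_1$ sufficiently large in terms of $C_0$, and the alternatives $\|\Delta\|\ge\gamma\tau$.*

1. *If $\gamma>1$, the smallest power of (2.2) over these alternatives tends to one.*
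2. *If $0<\gamma<1$, the smallest power of any test of asymptotic level $\alpha$ is at most*
$$\Phi\Big(\sqrt{-\tfrac12\log(1-\gamma^2)}-q_\alpha\Big)+o(1).$$

**Remark 2.3.** If $n_1=n_2$ and $p\le N$, then (2.4) holds for every $\Sigma$. Some such condition is needed. For $\Sigma=I$ and $n_1=n_2$, positivity forces $\|\Delta\|\le2$, so $\mathcal A(\Sigma,\vartheta)$ is empty when $p/N$ is large. We make no optimality claim at an individual $\Sigma$ that violates (2.4), and we do not treat the critical case $\|\Delta\|/\tau\to1$. The exponents in Theorem 2.1 are not optimized.

## 3 Power comparisons

The values in this section are limits computed from the theorems. We report no simulations.

**A rotated spike.** Take Gaussian samples with $n_1=n_2=n$ and $p/n\to y$. Let $\Sigma_1=I+\theta e_1e_1^\top$ and $\Sigma_2=I+\theta e_2e_2^\top$, with fixed $\theta>\sqrt{2y}$. The nonzero eigenvalues of $\Delta$ are $\pm\theta$, and $\tau\to\sqrt{2y}$. Hence (2.2) is consistent.

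The spectra of $S_1$ and $S_2$ have exactly the joint law that they have when both covariance matrices equal $\Sigma_1$. Tests based on these two spectra therefore have no power beyond their level. The Li–Chen statistic has only a bounded shift. By the joint limit theorem of Lam et al. (2025, Lemma 4.2), the power of their combined test stays bounded away from one.

**A rank-one difference.** Take Gaussian samples and $\Delta=\gamma\tau ee^\top$, with any background covariance satisfying (A3). The Li–Chen test has limiting power $\Phi(\gamma^2/2-q_\alpha)$. The table shows $\alpha=0.05$. Its last row uses (2.3) with $\vartheta=\gamma$ when $\gamma<1$, and (2.2) when $\gamma>1$.

| $\gamma$ | 0.5 | 0.9 | 0.99 | 1.1 |
|---|---|---|---|---|
| Li–Chen | 0.064 | 0.108 | 0.124 | 0.149 |
| Tests of Section 2 | 0.103 | 0.232 | 0.403 | 1 |

## 4 Proofs

### 4.1 Outline for the proofs

We write $\det(I-zA)$ as the determinant of a block matrix $L$ that is linear in the data, up to a diagonal term. Sharp matrix concentration compares $L$ with a free model. That model factorizes approximately into creation and annihilation parts, by a device of Lehner (1999). Both factors can be inverted by a Neumann series when $|z|\tau<1$. This gives Lemma 4.2, and a homotopy then counts the outliers.

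For Theorem 2.2, we add the observations one at a time and obtain a martingale. For Theorem 2.3, we place a prior on the eigenvectors of $\Delta$. The second moment of its likelihood ratio is fully accounted for by $\Lambda_\vartheta$. Such a comparison goes back to Janson (1995), and Banerjee and Ma (2018) use it for spiked models.

Constants $C$ do not depend on $N$ and may change from line to line. Inequalities are asserted for large $N$.

### 4.2 Proof of Theorem 2.1

By location invariance, we take $\mu_1=\mu_2=0$. Let $X$ have the observations $x_1^\top,\dots,x_N^\top$ as rows, so that $Y=HX$. Write $\Sigma_{(j)}$ and $\Gamma_{(j)}$ for the matrices belonging to $x_j$, and $w_j=W_{jj}$. We interleave the samples so that
$$b_j:=\sum_{l\le j}w_l=O(1/N)\quad\text{for all }j.$$
To achieve this, take the next observation from sample 1 when $b_j\le0$ and from sample 2 otherwise, until one sample is exhausted. The remaining partial sums move monotonically to $b_N=O(1/N)$. Reordering only conjugates $A$ by a permutation. Put
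$$D_0=\operatorname{diag}(\|x_j\|^2),\qquad K_0=XX^\top-D_0,\qquad E=D_0-\hat D .$$
Then $A=WH(XX^\top-\hat D)H=WH(K_0+E)H$.

We need two lemmas. The first is proved in Appendix A.2 and the second in Section 4.3.

**Lemma 4.1.** *Assume (A1)–(A3).*

*(a) We have $\mathbb EE_{jj}^2\le C$ and $\operatorname{tr}(WE)=o_{\mathbb P}(1)$. With probability tending to one, $\max_j|\|x_j\|^2-\operatorname{tr}\Sigma_{(j)}|\le N^{7/8}$. Moreover,*
$$\operatorname{tr}(S_1-S_2)-\operatorname{tr}\Delta=\sum_jw_j\big(\|x_j\|^2-\operatorname{tr}\Sigma_{(j)}\big)+o_{\mathbb P}(1).$$

*(b) We have $\operatorname{tr}A^2=\|\Delta\|_F^2+O_{\mathbb P}(1)$, $\hat\tau^2=\tau^2+O_{\mathbb P}(1/N)$ and $\hat\omega^2=\omega^2+o_{\mathbb P}(1)$.*

Let $\Pi_j$ be the projection on the first $j$ coordinates of $\mathbb R^N$, and let $\mathcal Q=\{H,\Pi_1,\dots,\Pi_N\}$. Each $Q\in\mathcal Q$ is a direct sum of projections $Q_1,Q_2$ acting on the two samples. Define
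$$\Delta_Q=\frac{\operatorname{rank}Q_1}{\nu_1}\Sigma_1-\frac{\operatorname{rank}Q_2}{\nu_2}\Sigma_2 .$$
Then $\Delta_H=\Delta$ and $\Delta_{\Pi_j}=s_j\Delta+b_j\Sigma_2$, where $s_j$ is the sum of the positive weights among $w_1,\dots,w_j$. In all cases $\|\Delta_Q\|_1\le CN\delta$.

For $z\in\mathbb C$ and $t\in[0,1]$, let $U=\sqrt{zt}\,W^{1/2}Q$, where $W^{1/2}$ is imaginary on sample 2. Thus $U^\top=U$ and $U^2=ztWQ$. For $D\in\{D_0,\hat D\}$, put
$$L=\begin{pmatrix}I+UDU&UX\\X^\top U&I-(1-t)z\Delta_Q\end{pmatrix},\qquad \bar G=(I-z\Delta_Q)^{-1},\qquad M=I_N\oplus\bar G,$$
$$\mathcal Z_Q(\varepsilon)=\{z:\ |z|\le(\tau+\varepsilon)^{-1},\ \|\bar G\|\le\varepsilon^{-2}\}.$$

**Lemma 4.2.** *Assume (A1)–(A3). There is a constant $C$ with the following property. Let $\varepsilon=\varepsilon_N\in(0,1/2]$ satisfy $C\delta\le\varepsilon^{26}$, and let $\mathcal V$ be a deterministic set of at most $N^2$ unit vectors in $\mathbb C^{N+p}$. With probability tending to one,*
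$$\|L^{-1}\|\le C\varepsilon^{-12},\qquad |u^\top(L^{-1}-M)v|\le C\varepsilon^{-26}\delta$$
*hold simultaneously for all $Q$, $D$, $t$, all $z\in\mathcal Z_Q(\varepsilon)$ and all $u,v\in\mathcal V$.*

**Proof of Theorem 2.1.** Take $Q=H$ and $D=\hat D$. If $\lambda\notin\mathcal U$ and $z=1/\lambda$, then $\|\bar G\|\le1+\|\Delta\|/\varepsilon$. Hence $z\in\mathcal Z_H(\varepsilon)$.

Conjugating $L$ by $U\oplus I$, and using continuity because $U$ is singular, gives
$$f_t(z):=\det L=\det\begin{pmatrix}I+ztWH\hat D&ztWHX\\X^\top&I-(1-t)z\Delta\end{pmatrix}.$$
This is a polynomial in $(z,t)$, with $f_0(z)=\det(I-z\Delta)$ and $f_1(z)=\det(I-zA)$. On the event of Lemma 4.2, $f_t(1/\lambda)\neq0$ for all $t\in[0,1]$ and all $\lambda\notin\mathcal U$. Taking $t=1$ shows that the spectrum of $A$ lies in $\mathcal U$.

Let $\mathcal C$ be a component of $\mathcal U$ not containing $0$. The set $\{z:1/z\in\mathcal C\}$ is bounded and open, and no $f_t$ vanishes on its boundary. By Hurwitz's theorem, the number of zeros of $f_t$ in this set does not depend on $t$. This proves (a).

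For $t=1$, the lower right block of $L^{-1}$ is $I+Y^\top(\lambda-A)^{-1}WY$. Also $\bar G=I+\Delta(\lambda-\Delta)^{-1}$. Since $\varepsilon^{-26}\delta\to0$, part (b) follows from Lemma 4.2. ∎

### 4.3 Proof of Lemma 4.2

**Step 1: Truncation.** Index the $Np$ coordinates of the vectors $\zeta$ by $\kappa$. With probability $1-O(1/N)$, none of them exceeds $N^{3/8}$ in modulus. Truncate them at this level and standardize them again, obtaining variables $\tilde\zeta_\kappa$. The truncation changes means by $O(N^{-21/8})$ and variances by $O(N^{-9/4})$. On the event just described, $X$ therefore changes by $O(N^{-7/8})$ in Frobenius norm.

Replace $D$ by $\operatorname{diag}(\operatorname{tr}\Sigma_{(j)})$ as well. By Lemma 4.1(a), with probability tending to one the two replacements change $L$ by at most $\delta$ in norm, for all parameter values with $|z|\le1/\tau$. The new matrix is
$$\tilde L=L_0+\Xi,\qquad \Xi=\sum_\kappa\tilde\zeta_\kappa B_\kappa .$$
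Here $L_0$ is deterministic and block diagonal, and the $B_\kappa$ are deterministic, complex symmetric and block off-diagonal. Since $\|U\|\le CN^{-1/2}$, we have for all real $(x_\kappa)$
$$\Big\|\sum_\kappa x_\kappa B_\kappa\Big\|_F^2\le\frac CN\sum_\kappa x_\kappa^2,\qquad \|\mathbb E\,\Xi^*\Xi\|+\|\mathbb E\,\Xi\Xi^*\|\le C.\tag{4.1}$$

**Step 2: The free model.** Let $l_\kappa$ be the creation operators on the full Fock space, so that $l_\kappa^*l_{\kappa'}=\mathbb 1\{\kappa=\kappa'\}$. Put
$$\ell_+=\sum_\kappa B_\kappa\otimes l_\kappa,\qquad \ell_-=\sum_\kappa B_\kappa\otimes l_\kappa^*,\qquad L_{\rm free}=L_0+\ell_++\ell_- .$$
We omit tensor factors equal to the identity. Fix $z\in\mathcal Z_Q(\varepsilon)$. Since $\ell_-M\ell_+=\mathbb E\,\Xi M\Xi$,
$$L':=(1+\ell_-M)M^{-1}(1+M\ell_+)=M^{-1}+\mathbb E\,\Xi M\Xi+\ell_++\ell_- .$$
A direct computation gives
$$\mathbb E\,\Xi M\Xi=U\operatorname{diag}(\operatorname{tr}\Sigma_{(j)}\bar G)\,U\oplus zt\Delta_Q,$$
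and hence
$$L_{\rm free}-L'=U\operatorname{diag}\big(\operatorname{tr}\Sigma_{(j)}(I-\bar G)\big)U\oplus0 .$$
As $\bar G-I=z\bar G\Delta_Q$ has nuclear norm at most $C\varepsilon^{-2}N\delta$,
$$\|L_{\rm free}-L'\|\le C\varepsilon^{-2}\delta.\tag{4.2}$$

To invert $L'$, consider the positive map $\mathcal T(Z)=\sum_\kappa B_\kappa^*M^*ZMB_\kappa$. We have $(M\ell_+)^*Z(M\ell_+)=\mathcal T(Z)$, so $\|(M\ell_+)^k\|^2=\|\mathcal T^k(I)\|$. Because $M$ and the $B_\kappa$ are symmetric, $(\ell_-M)^*$ is obtained from $M\ell_+$ by complex conjugation of the matrix coefficients. Thus $\|(\ell_-M)^k\|^2=\|\mathcal T^k(I)\|$ too.

For $Z\succeq0$ of the appropriate size,
$$\mathcal T(Z\oplus0)=0\oplus\sum_j(U^*ZU)_{jj}\Sigma_{(j)},\qquad \mathcal T(0\oplus Z)=U^*\operatorname{diag}(\operatorname{tr}\Sigma_{(j)}\bar G^*Z\bar G)\,U\oplus0 .$$
With $\Sigma_*=\sum_in_i\nu_i^{-2}\Sigma_i$, it follows that
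$$\begin{aligned}\mathcal T^2(0\oplus Z)&=0\oplus|zt|^2\sum_i\frac{\operatorname{rank}Q_i}{\nu_i^2}\operatorname{tr}(\Sigma_i\bar G^*Z\bar G)\,\Sigma_i\\&\preceq|z|^2\max_i\operatorname{tr}(\Sigma_i\bar G^*Z\bar G)\,(0\oplus\Sigma_*).\end{aligned}\tag{4.3}$$
Now $\operatorname{tr}\Sigma_i\Sigma_*=\tau^2+O(\delta)$. The nuclear norm bound on $\bar G-I$ then gives $\operatorname{tr}(\Sigma_i\bar G^*\Sigma_*\bar G)=\tau^2+O(\varepsilon^{-4}\delta)$. Since $|z|\le(\tau+\varepsilon)^{-1}$,
$$\mathcal T^2(0\oplus\Sigma_*)\preceq(1-\varepsilon/C)(0\oplus\Sigma_*).$$
For a general $Z\succeq0$, the right side of (4.3) is at most $C\varepsilon^{-4}\|Z\|\,(0\oplus N\Sigma_*)$, and $\|N\Sigma_*\|\le C$. Also $\|\mathcal T(I\oplus0)\|\le C$, and $\mathcal T$ has norm at most $C\varepsilon^{-4}$. Consequently
$$\|\mathcal T^k(I)\|\le C\varepsilon^{-8}(1-\varepsilon/C)^{k/2}.$$
The Neumann series now shows that $1+M\ell_+$ and $1+\ell_-M$ have inverses of norm at most $C\varepsilon^{-5}$. Hence $\|L'^{-1}\|\le C\varepsilon^{-12}$.

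For unit vectors $u,v$, (4.1) gives
$$\|u^\top M\ell_+\|^2=\sup_{\|x\|=1}\sum_\kappa|u^\top MB_\kappa x|^2\le C\varepsilon^{-4}/N,$$
and the same bound holds for $\|\ell_-Mv\|^2$. Insert
$$u^\top(1+M\ell_+)^{-1}=u^\top-u^\top M\ell_+(1+M\ell_+)^{-1},$$
and its counterpart on the right, into $L'^{-1}=(1+M\ell_+)^{-1}M(1+\ell_-M)^{-1}$. This yields $\|u^\top L'^{-1}v-u^\top Mv\|\le C\varepsilon^{-14}N^{-1/2}$. Together with (4.2),
$$\|L_{\rm free}^{-1}\|\le C\varepsilon^{-12},\qquad \|u^\top L_{\rm free}^{-1}v-u^\top Mv\|\le C\varepsilon^{-26}\delta.\tag{4.4}$$
In the second bound, $u^\top L_{\rm free}^{-1}v$ is an operator on the Fock space.

**Step 3: Transfer to $L$.** For $a\in\mathbb C$, define the bordered matrix
$$L^a=\begin{pmatrix}L&v\\u^\top&a\end{pmatrix},$$
and define $\tilde L^a$ and $L^a_{\rm free}$ in the same way. Let $s_{\min}(\cdot)$ be the reciprocal of the norm of the inverse, and zero if there is no inverse.

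Apply Theorem A.1 with $x=\log^2N$ to the Hermitian dilations of $\tilde L$ and $\tilde L^a$. By (4.1), its parameters satisfy $\sigma\le C$, $\upsilon\le CN^{-1/2}$ and $R\le CN^{-1/8}$. Its error term is therefore at most $\delta$, and its failure probability is smaller than any power of $1/N$.

These matrices and their free models are Lipschitz functions of $(\sqrt z,\sqrt t,a)$, with constants polynomial in $N$. Take a union bound over $\mathcal Q$, $\mathcal V^2$ and a net of polynomial size, and use Step 1. With probability tending to one, for all parameter values with $|z|\le1/\tau$ and $|a|\le N$,
$$s_{\min}(L)\ge s_{\min}(L_{\rm free})-C\delta,\qquad s_{\min}(L^a)\ge s_{\min}(L^a_{\rm free})-C\delta.\tag{4.5}$$
With (4.4), the first inequality proves $\|L^{-1}\|\le C\varepsilon^{-12}$.

Let $e=C'\varepsilon^{-26}\delta\le1$, with $C'$ large, and suppose that $|a-u^\top Mv|\ge e$. By (4.4), the Schur complement $a-u^\top L_{\rm free}^{-1}v$ has an inverse of norm at most $2/e$. Block inversion gives $s_{\min}(L^a_{\rm free})\ge e\,\varepsilon^{24}/C$. So $L^a$ is invertible by (4.5), provided that $|a|\le N$.

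But $L^a$ is singular at $a=u^\top L^{-1}v$, and this number has modulus at most $C\varepsilon^{-12}\le N$. Hence $|u^\top(L^{-1}-M)v|<e$. ∎

### 4.4 Proof of Theorem 2.2

Rescale the data so that $\tau=1$, and write $\Sigma=\Sigma_2$. Now $\delta=O(N^{-1/25})$. Fix $\varrho'<\varrho$. All estimates below are uniform in $j$ and in $|z|,|z'|\le\varrho'$. This disc lies in $\mathcal Z_Q(\varepsilon)$ for all $Q\in\mathcal Q$ and some fixed $\varepsilon>0$.

**Step 1: A recursion.** For $Q=\Pi_j$, $t=1$ and $D=D_0$, the diagonal blocks of $L^{-1}$ are
$$\mathcal G_j=(I-UK_0U)^{-1},\qquad G_j=I+X^\top U\mathcal G_jUX .$$
Put $R_j=G_j-I$ and $d_j=\det(I-UK_0U)$, with $G_0=I$ and $d_0=1$. These depend only on $x_1,\dots,x_j$. The matrix $G_j$ is symmetric, rational in $z$, and real for real $z$. Adding one row and one column to $I-UK_0U$ gives
$$d_j=d_{j-1}(1-\eta_j),\qquad \eta_j=zw_jx_j^\top R_{j-1}x_j,\qquad (\mathcal G_j)_{jj}=\frac1{1-\eta_j},$$
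$$G_j=G_{j-1}+\frac{zw_j}{1-\eta_j}\,G_{j-1}x_jx_j^\top G_{j-1}.\tag{4.6}$$

We choose $\mathcal V$ as follows. In the first block, take the coordinate vectors and the normalized indicators of the two samples. In the second block, take orthonormal eigenbases of $\Delta$ and of $\Sigma$, and the normalized nonzero columns of $\Gamma_1$ and $\Gamma_2$.

Let $\Omega_j$ be the event that, for every $l\le j$, we have $\|x_l\|^2\le CN$ and the bounds of Lemma 4.2 hold for $Q=\Pi_l$, $t=1$, $D=D_0$ and all $|z|\le\varrho'$. It depends only on $x_1,\dots,x_j$, and $\Omega=\Omega_N$ has probability tending to one. On $\Omega_j$, we have $\|G_j\|\le C$ and $|\eta_j|\le1/2$. Since $\bar G=(I-zs_j\Delta)^{-1}+O(1/N)$ in norm and $\|\Delta\|_1\le C$, we also have
$$\begin{gathered}\operatorname{tr}\Delta R_j=\operatorname{tr}\Delta\{(I-zs_j\Delta)^{-1}-I\}+O(\delta),\\ |\operatorname{tr}\Sigma^2R_j|+\sum_a|(\Gamma_i^\top R_j\Gamma_i)_{aa}|=O(N\delta).\end{gathered}\tag{4.7}$$

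Let $\mathbb E_j$ denote conditional expectation given $x_1,\dots,x_j$. If a matrix $B$ depends only on $x_1,\dots,x_{j-1}$ and has bounded norm on $\Omega_{j-1}$, put
$$m_j(B)=w_j\big(x_j^\top Bx_j-\operatorname{tr}\Sigma_{(j)}B\big)\mathbb 1_{\Omega_{j-1}} .$$
This is a martingale difference, with $L^4$ norm $O(N^{-1/2})$ by Lemma A.1. On $\Omega$, the quantity $w_jx_j^\top Bx_j$ is bounded, and
$$w_jx_j^\top Bx_j=m_j(B)+w_j\operatorname{tr}\Sigma B+O(1/N).\tag{4.8}$$
We write $O_q(x)$ for a variable whose product with $\mathbb 1_\Omega$ has $L^q$ norm $O(x)$.

We repeatedly use summation by parts:
$$\sum_{l\le j}w_l\varphi_{l-1}=b_j\varphi_j-\sum_{l\le j}b_l(\varphi_l-\varphi_{l-1}).\tag{4.9}$$
Suppose that $\varphi_l$ is the trace of a fixed product of the matrices $\Sigma$, $G_l(z)$ and $G_l(z')$. On $\Omega$ it is $O(N)$, and its increments are $O(1)$, because the update (4.6) has rank one. The sum (4.9) is then $O(1)$.

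**Step 2: Two traces.** Put
$$m_j=m_j(R_{j-1}),\qquad h_j=\operatorname{tr}\Sigma R_j,\qquad F_j(z,z')=\operatorname{tr}\Sigma G_j(z)\Sigma G_j(z').$$
On $\Omega$,
$$\eta_j=zm_j+zw_jh_{j-1}+z(s_j-s_{j-1})\operatorname{tr}\Delta R_{j-1},\tag{4.10}$$
and the last term is $O(1/N)$.

Abbreviate $G=G_{j-1}(z)$. By (4.6), $h_j-h_{j-1}=zw_jx_j^\top G\Sigma Gx_j/(1-\eta_j)$. Use (4.8), (4.10), the expansion $(1-\eta_j)^{-1}=1+\eta_j+O(|\eta_j|^2)$, and the bound $|h_{j-1}|\le CN$. We obtain
$$h_j-h_{j-1}=zw_jF_{j-1}(z,z)+\psi_j+e_j,\tag{4.11}$$
where
$$\psi_j=zm_j(G\Sigma G)+z^2w_jF_{j-1}(z,z)\,m_j,\qquad |e_j|\le C\Big(|m_j|^2+|m_j(G\Sigma G)|^2+\frac{1+|h_{j-1}|}N\Big).$$
The $\psi_j$ are martingale differences with $L^2$ norm $O(N^{-1/2})$. Summing (4.11) and using (4.9),
$$\|h_j\mathbb 1_\Omega\|_{L^2}\le C+\frac CN\sum_{l<j}\|h_l\mathbb 1_\Omega\|_{L^2}.$$
Gronwall's inequality gives
$$h_j=O_2(1),\qquad e_j=O_2(1/N),\qquad \eta_j=zm_j+O_2(1/N).\tag{4.12}$$

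Let primes denote evaluation at $z'$. By (4.6),
$$F_j-F_{j-1}=\frac{zw_jx_j^\top G\Sigma G'\Sigma Gx_j}{1-\eta_j}+\frac{z'w_jx_j^\top G'\Sigma G\Sigma G'x_j}{1-\eta_j'}+\frac{zz'(w_jx_j^\top G\Sigma G'x_j)^2}{(1-\eta_j)(1-\eta_j')}.$$
Replace each quadratic form by the trace in (4.8), and each denominator by one. The error is $O_2(N^{-1/2})$. After this replacement, the first two terms sum to $O(1)$ by (4.9), and the third equals $zz'w_j^2F_{j-1}^2$.

Put $g_j=\operatorname{tr}\Sigma^2\sum_{l\le j}w_l^2$. Its increments are $O(1/N)$, and $g_N=1+O(1/N)$. The ratio $\bar F_j=F_j/\operatorname{tr}\Sigma^2$ is bounded on $\Omega$ and satisfies
$$\bar F_j=1+zz'\sum_{l\le j}(g_l-g_{l-1})\bar F_{l-1}^2+O_2(N^{-1/2}).$$
The sequence $(1-zz'g_j)^{-1}$ satisfies the same equation with error $O(1/N)$. A second use of Gronwall's inequality gives
$$\bar F_j=(1-zz'g_j)^{-1}+O_2(N^{-1/2}).\tag{4.13}$$

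**Step 3: Expansion of the determinant.** By Lemma A.1 and (4.7), on $\Omega$,
$$\mathbb E_{j-1}m_jm_j'=2w_j^2\big(F_{j-1}-\operatorname{tr}\Sigma^2+O(N\delta)\big).$$
In particular, the fourth cumulants contribute only to the error term. With (4.13),
$$zz'\sum_j\mathbb E_{j-1}m_jm_j'=-2\log(1-zz')-2zz'+O_1(\delta)=\sum_{k\ge2}\frac2k(zz')^k+O_1(\delta).\tag{4.14}$$
By (4.12), $\sum_j|\eta_j|^3=O_1(N^{-1/2})$. Also $\sum_j(m_j^2-\mathbb E_{j-1}m_j^2)=O_2(N^{-1/2})$. Therefore
$$-\log d_N=\sum_j\eta_j-\log(1-z^2)-z^2+O_1(\delta).$$

It remains to sum the three terms in (4.10). The first gives the martingale $\mathcal M(z)=z\sum_jm_j$. By (4.7), the third gives a Riemann sum, equal up to $O(\delta)$ to
$$z\int_0^1\operatorname{tr}\Delta\{(I-zs\Delta)^{-1}-I\}\,ds=\sum_{k\ge2}\frac{z^k\operatorname{tr}\Delta^k}k .$$
For the second, (4.9), (4.11) and (4.12) give
$$z\sum_jw_jh_{j-1}=-z^2\sum_jb_jw_jF_{j-1}(z,z)+O_2(1/N).$$
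We have $2b_jw_j=w_j^2+b_j^2-b_{j-1}^2$. Summation by parts shows that $\sum_j(b_j^2-b_{j-1}^2)F_{j-1}=O(1/N)$. By (4.13), the second term therefore contributes $\frac12\log(1-z^2)+O_2(N^{-1/2})$. Altogether,
$$-\log d_N(z)+\beta(z)-\sum_{k\ge2}\frac{z^k\operatorname{tr}\Delta^k}k=\mathcal M(z)+O_1(\delta).\tag{4.15}$$
The remainder is analytic in $z$ on $\Omega$. By Cauchy's formula, it is $o_{\mathbb P}(1)$ uniformly on smaller discs.

The function $\mathcal M$ is analytic, with $\mathbb E|\mathcal M(z)|^2\le C$. It is therefore tight on $B(0,\varrho')$, by Cauchy's formula and Montel's theorem. Since $\sum_j\mathbb E|m_j|^4=O(1/N)$, Theorem A.2 and (4.14) give the stated finite-dimensional limits at real points. These determine the limit function.

By Lemma 4.1(a), $\operatorname{tr}(S_1-S_2)-\operatorname{tr}\Delta=\sum_jm_j(I)+o_{\mathbb P}(1)$. On $\Omega$, this martingale has conditional variance $\omega^2+o(1)$. Its conditional covariance with $\mathcal M(z)$ is $O(\delta)$, by Lemma A.1 and (4.7). This gives the joint convergence.

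**Step 4: Estimated means.** Let $Q=\Pi_N$ and $t=1$, so that $U^2=zW$. Put $B=U(K_0+E)U$ and $P=I-H$. Jacobi's formula for complementary minors gives
$$\det(I-zA)=\det(I-HBH)=\det(I-B)\,\det\big(P(I-B)^{-1}P\big|_{\operatorname{ran}P}\big).$$
The range of $P$ is spanned by the two sample indicators. By Lemma 4.2 with $D=\hat D$, the last factor is $1+O(\delta)$ with probability tending to one.

Next, $\det(I-B)=d_N\det(I-z\mathcal G_NWE)$. Lemma 4.1(a) gives $\|WE\|_F=O_{\mathbb P}(N^{-1/2})$ and $\sum_j|w_jE_{jj}|=O_{\mathbb P}(1)$. As $(\mathcal G_N)_{jj}=1+O(\delta)$ on $\Omega$,
$$\log\det(I-z\mathcal G_NWE)=-z\operatorname{tr}(WE)+O(\delta)\sum_j|w_jE_{jj}|+O(\|WE\|_F^2)=o_{\mathbb P}(1).$$
Thus $\det(I-zA)/d_N(z)\to1$ uniformly in probability, and (4.15) completes the proof. ∎

### 4.5 Proof of Corollary 2.1

The coefficient of $z^2$ in $Z_N$ is $(\operatorname{tr}A^2+\tau^2-\|\Delta\|_F^2)/(2\tau^2)$, and it converges to $\xi_2$. Under $\mathsf H_0$, Theorem 2.1 gives $\rho(A)\le\tau+N^{-1/750}$ with probability tending to one. With Lemma 4.1(b), this proves that (2.2) has asymptotic level $\alpha$.

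Put $\vartheta^{(k)}=\sum_a\vartheta_a^k$, so that $\sigma_\vartheta^2=\sum_{k\ge1}(\vartheta^{(k)})^2/(2k)$. Suppose that $\|\Delta\|_1=O(1)$ and $\limsup\|\Delta\|/\tau\le1$. Evaluate $Z_N$ at the points $\vartheta_a\tau/\hat\tau$. Along any subsequence on which $\omega$ and $\tau$ converge,
$$\Lambda_\vartheta-\sum_{k\ge1}\frac{\vartheta^{(k)}\operatorname{tr}\Delta^k}{2k\tau^k}\ \xrightarrow{\ \mathcal D\ }\ \mathcal N\Big(0,\ \sigma_\vartheta^2+\vartheta_+^2\Big(\lim\frac{\omega^2}{4\tau^2}-\frac12\Big)\Big).\tag{4.16}$$
The variance is at least $(\vartheta^{(2)})^2/4>0$. Taking $\Delta=0$ gives the level of (2.3).

For consistency, pass to a subsequence on which $\|\Delta\|_F$ either diverges or is bounded. In the first case, the first statistic in (2.2) diverges by Lemma 4.1(b).

In the second case, $\|\Delta\|_1=O(\sqrt p)$, and only boundedly many eigenvalues of $\Delta$ exceed $\tau$ in modulus. By hypothesis, $\liminf\|\Delta\|/\tau>1$. The component of $\mathcal U$ containing an eigenvalue of largest modulus is thus a union of boundedly many discs of radius $\varepsilon$, and it does not contain $0$. Theorem 2.1 gives $\rho(A)\ge\|\Delta\|-C\varepsilon$ with probability tending to one, so the test rejects. ∎

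### 4.6 Proofs of Theorem 2.3 and Corollary 2.2

For Gaussian data, $\omega^2=2\tau^2+o(1)$. By (4.16), $\Lambda_\vartheta$ converges to $\mathcal N(0,\sigma_\vartheta^2)$ under $\mathsf H_0$. It converges to $\mathcal N(\sigma_\vartheta^2,\sigma_\vartheta^2)$ along every sequence of alternatives of rank $r$ for which the nonzero eigenvalues of $\Delta/\tau$ tend to $\vartheta$. This proves part (a).

For part (b), take the means to be zero. Put
$$c_1=n_2/N,\qquad c_2=n_1/N,\qquad c_*=\max(c_1,c_2),\qquad n_*=n_1n_2/N,\qquad \Theta=\tau_\Sigma\operatorname{diag}(\vartheta_a).$$
The alternatives have the form $(\Sigma+c_1\Delta,\ \Sigma-c_2\Delta)$. Condition (2.4) reads $c_*^2(\operatorname{tr}\Sigma)^2\le n_*\operatorname{tr}\Sigma^2$. It suffices to prove the bound along a subsequence of any given subsequence.

**Step 1: Reduction to finitely many eigenvalues.** Fix a small $\eta>0$. Round the eigenvalues of $\Sigma$ down to multiples of $\eta$, and replace by zero every rounded value that occurs fewer than $\eta^2p$ times. The result $\tilde\Sigma\preceq\Sigma$ has boundedly many distinct nonzero eigenvalues $\lambda_l$, with multiplicities $p_l\ge\eta^2p$. Put $T_k=\operatorname{tr}\tilde\Sigma^k$. Then $T_1\le\operatorname{tr}\Sigma$ and $T_2\ge(1-C\eta)\operatorname{tr}\Sigma^2$.

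Adding independent $\mathcal N(0,\Sigma-\tilde\Sigma)$ noise to every observation turns the problem at $\tilde\Sigma$ into the problem at $\Sigma$, with the same $\Delta$. We may therefore bound the power of randomized tests at $\tilde\Sigma$, and we work on its range.

Along a subsequence, $\Theta/\tau_{\tilde\Sigma}\to\operatorname{diag}(\vartheta_a')$, where $|\vartheta_a'-\vartheta_a|\le C\eta$. For small $\eta$, (2.4) provides a constant $\gamma_0<1$ such that
$$n_*\|\Theta\|^2/T_2\le\gamma_0,\qquad c_*\|\Theta\|T_1/T_2\le\gamma_0.\tag{4.17}$$

**Step 2: The prior.** Let the $O_l$ be independent, uniformly distributed $p_l\times r$ matrices with orthonormal columns. In an eigenbasis of $\tilde\Sigma$, let $V$ have row blocks $\lambda_l\sqrt{p_l/T_2}\,O_l$. Then
$$V^\top V=I,\qquad V^\top\tilde\Sigma^{-1}V=(T_1/T_2)I .$$
The matrix $\Delta=V\Theta V^\top$ has the required eigenvalues. By (4.17), $\|c_i\tilde\Sigma^{-1/2}\Delta\tilde\Sigma^{-1/2}\|\le\gamma_0<1$. So every draw defines positive definite alternatives on the range of $\tilde\Sigma$, and yields a member of $\mathcal A(\Sigma,\vartheta)$ after the noise is added. Let $\mathsf L$ be the likelihood ratio of the mixture $\mathbb P_1$ with respect to the null law $\mathbb P_0$.

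**Step 3: The second moment.** For symmetric $B,B'$ of norm less than one, the likelihood ratios of $\mathcal N(0,I+B)$ and $\mathcal N(0,I+B')$ with respect to $\mathcal N(0,I)$ have inner product $\det(I-BB')^{-1/2}$. Let $V'$ be an independent copy of $V$, and put
$$J=V^\top\tilde\Sigma^{-1}V'=T_2^{-1}\sum_lp_l\lambda_lJ_l,\qquad J_l=O_l^\top O_l' .$$
Expanding the logarithm of the determinant gives $\mathbb E_0\mathsf L^2=\mathbb Ee^\Psi$, where
$$\Psi=\sum_{k\ge1}\frac{n_1c_1^{2k}+n_2c_2^{2k}}{2k}\operatorname{tr}(\Theta J\Theta J^\top)^k .$$

We have $n_1c_1^{2k}+n_2c_2^{2k}\le n_*c_*^{2k-2}$, with equality for $k=1$. Let $\|\cdot\|_{2k}$ be the Schatten norm. Then $|\operatorname{tr}(\Theta J\Theta J^\top)^k|\le\|\Theta\|^{2k}\|J\|_{2k}^{2k}$. Use the triangle inequality, followed by Hölder's inequality for the factorization
$$p_l\lambda_lx_l=(p_lx_l^{2k})^{1/(2k)}\,(p_l\lambda_l^2)^{1/(2k)}\,(p_l\lambda_l)^{1-1/k},\qquad x_l=\|J_l\|_{2k}.$$
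This gives
$$\|J\|_{2k}^{2k}\le\frac1{T_2}\Big(\frac{T_1}{T_2}\Big)^{2k-2}\sum_lp_l\operatorname{tr}(J_lJ_l^\top)^k .$$
With (4.17), we conclude that
$$\Psi\le-\gamma_0\sum_l\frac{p_l}2\log\det(I-J_lJ_l^\top).\tag{4.18}$$

The $J_l$ are independent, with the densities given in Lemma A.2. The integral of $\det(I-JJ^\top)^s$ over $r\times r$ contractions is of exact order $s^{-r^2/2}$ as $s\to\infty$. Hence (4.18) shows that $\mathbb Ee^{\kappa\Psi}$ is bounded for $1<\kappa<1/\gamma_0$. Thus $e^\Psi$ is uniformly integrable.

By Lemma A.2, $\sqrt{T_2}\,J$ converges in law to a matrix $(\xi_{ab})$ of independent standard normal variables. The terms of $\Psi$ with $k\ge2$ sum to $O_{\mathbb P}(1/N)$. So $\Psi$ converges in law to $\frac12\sum_{a,b}\vartheta_a'\vartheta_b'\xi_{ab}^2$, and
$$\mathbb E_0\mathsf L^2\to\prod_{a,b}(1-\vartheta_a'\vartheta_b')^{-1/2}=e^{\sigma^2},\qquad \sigma:=\sigma_{\vartheta'}.\tag{4.19}$$

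**Step 4: Identification of the likelihood ratio.** Let $\mathsf L_\infty=e^{\sigma\xi-\sigma^2/2}$, with $\xi$ standard normal. For $K>0$, let $\mathsf L_K=\min(e^{\Lambda_{\vartheta'}-\sigma^2/2},K)$. The limits used for part (a) apply under $\mathbb P_0$ and, being uniform, under $\mathbb P_1$. With (4.19),
$$\mathbb E_0(\mathsf L-\mathsf L_K)^2=\mathbb E_0\mathsf L^2-2\,\mathbb E_1\mathsf L_K+\mathbb E_0\mathsf L_K^2\ \longrightarrow\ \mathbb E(\mathsf L_\infty-K)_+^2 .$$
The limit vanishes as $K\to\infty$. Hence $\mathbb E_0(\mathsf L-k)_+\to\mathbb E(\mathsf L_\infty-k)_+$ for every $k>0$.

Every test satisfies $\mathbb E_1\phi_N\le k\,\mathbb E_0\phi_N+\mathbb E_0(\mathsf L-k)_+$. Choosing $k=e^{\sigma q_\alpha-\sigma^2/2}$ gives $\limsup\mathbb E_1\phi_N\le\Phi(\sigma-q_\alpha)$. The smallest power is at most the average power, and letting $\eta\to0$ proves (b). ∎

**Proof of Corollary 2.2.** The first assertion is Corollary 2.1, applied along arbitrary sequences of alternatives. For the second, let $\Sigma$ be an orthogonal projection of rank $\min(p,n_1,n_2)$. It satisfies (2.4). Take $r=1$ and $\vartheta\in(\gamma,1)$. For large $N$, the members of $\mathcal A(\Sigma,\vartheta)$ satisfy $\|\Delta\|\ge\gamma\tau$, and they satisfy (A3) if $C_1$ is large. Apply Theorem 2.3(b) and let $\vartheta\downarrow\gamma$. ∎

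## References

- Bai, Z. and Silverstein, J. W. (2010). *Spectral Analysis of Large Dimensional Random Matrices*, 2nd ed. Springer.
- Baik, J., Ben Arous, G. and Péché, S. (2005). Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices. *Ann. Probab.* 33.
- Bandeira, A. S., Boedihardjo, M. T. and van Handel, R. (2023). Matrix concentration inequalities and free probability. *Invent. Math.* 234.
- Banerjee, D. and Ma, Z. (2018). Asymptotic normality and analysis of variance of log-likelihood ratios in spiked random matrix models. Preprint.
- Bao, Z., Cheong, K. M., Lee, J. and Li, Y. (2025). Signal detection from spiked noise via asymmetrization. arXiv:2504.19450.
- Beisson, R., Vallet, P., Giremus, A. and Ginolhac, G. (2024). A new statistic for testing covariance equality in high-dimensional Gaussian low-rank models. arXiv:2404.07100.
- Bordenave, C., Chafaï, D. and García-Zelada, D. (2022). Convergence of the spectral radius of a random matrix through its characteristic polynomial. *Probab. Theory Related Fields* 182.
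- Bordenave, C., Lelarge, M. and Massoulié, L. (2018). Nonbacktracking spectrum of random graphs: community detection and nonregular Ramanujan graphs. *Ann. Probab.* 46.
- Brailovskaya, T. and van Handel, R. (2024). Universality and sharp matrix concentration inequalities. *Geom. Funct. Anal.* 34.
- Cai, T. T. and Ma, Z. (2013). Optimal hypothesis testing for high dimensional covariance matrices. *Bernoulli* 19.
- Chen, Y., Cheng, C. and Fan, J. (2021). Asymmetry helps: eigenvalue and eigenvector analyses of asymmetrically perturbed low-rank matrices. *Ann. Statist.* 49.
- Defilippis, L., Dandi, Y., Mergny, P., Krzakala, F. and Loureiro, B. (2025). Optimal spectral transitions in high-dimensional multi-index models. arXiv:2502.02545.
- Dobriban, E. (2017). Sharp detection in PCA under correlations: all eigenvalues matter. *Ann. Statist.* 45.
- Eaton, M. L. (1989). *Group Invariance Applications in Statistics*. IMS.
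- Fan, J., Liao, Y. and Yao, J. (2015). Power enhancement in high-dimensional cross-sectional tests. *Econometrica* 83.
- Hall, P. and Heyde, C. C. (1980). *Martingale Limit Theory and Its Application*. Academic Press.
- Hansen, P. R., Ploberger, W. and Tong, C. (2026). Local optimality and rigidity of Frobenius tests for dense high-dimensional covariance alternatives. arXiv:2609.27200.
- Janson, S. (1995). Random regular graphs: asymptotic distributions and contiguity. *Combin. Probab. Comput.* 4.
- Johnstone, I. M. and Onatski, A. (2020). Testing in high-dimensional spiked models. *Ann. Statist.* 48.
- Kong, W. and Valiant, G. (2017). Spectrum estimation from samples. *Ann. Statist.* 45.
- Krzakala, F., Mergny, P. and Piccolo, V. (2026). Spectral phase transitions in Gaussian multi-index models. arXiv:2608.12183.
- Lam, T., Dörnemann, N. and Dette, H. (2025). A new two-sample test for covariance matrices in high dimensions: U-statistics meet leading eigenvalues. arXiv:2506.06550.
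- Latała, R. (2005). Some estimates of norms of random matrices. *Proc. Amer. Math. Soc.* 133.
- Lehner, F. (1999). Computing norms of free operators with matrix coefficients. *Amer. J. Math.* 121.
- Li, J. and Chen, S. X. (2012). Two sample tests for high-dimensional covariance matrices. *Ann. Statist.* 40.
- Maillard, A., Krzakala, F., Lu, Y. M. and Zdeborová, L. (2022). Construction of optimal spectral methods in phase retrieval. *Proc. Mach. Learn. Res.* 145.
- Onatski, A., Moreira, M. J. and Hallin, M. (2013). Asymptotic power of sphericity tests for high-dimensional data. *Ann. Statist.* 41.
- Onatski, A., Moreira, M. J. and Hallin, M. (2014). Signal detection in high dimension: the multispiked case. *Ann. Statist.* 42.
- Zhang, Y., Ji, H. C., Venkataramanan, R. and Mondelli, M. (2025). Spectral estimators for structured generalized linear models via approximate message passing. *Math. Stat. Learn.* 8.
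- Zhang, Z., Zheng, S., Pan, G. and Zhong, P.-S. (2022). Asymptotic independence of spiked eigenvalues and linear spectral statistics for large sample covariance matrices. *Ann. Statist.* 50.
- Zhu, L., Lei, J., Devlin, B. and Roeder, K. (2017). Testing high-dimensional covariance matrices, with application to detecting schizophrenia risk genes. *Ann. Appl. Stat.* 11.

## A Appendix

### A.1 Background results

**Theorem A.1** (Bandeira et al., 2023, Theorem 2.1, combined with Brailovskaya and van Handel, 2024, Theorem 2.6). *Let $Z=Z_0+\sum_\kappa\zeta_\kappa Z_\kappa$, where the $Z_0,Z_\kappa$ are deterministic Hermitian $d\times d$ matrices and the $\zeta_\kappa$ are independent real variables with mean $0$ and variance $1$. Suppose that $\|\zeta_\kappa Z_\kappa\|\le R$ almost surely. Let $\sigma^2=\|\sum_\kappa Z_\kappa^2\|$, and let $\upsilon^2$ be the norm of the covariance matrix of the entries of $Z$. Put $Z_{\rm free}=Z_0\otimes1+\sum_\kappa Z_\kappa\otimes(l_\kappa+l_\kappa^*)$. For $x\ge0$, with probability at least $1-2de^{-x}$, every eigenvalue of $Z$ is within*
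$$C\big\{\sqrt{\upsilon\sigma}\,(\log d)^{3/4}+\upsilon x^{1/2}+R^{1/3}\sigma^{2/3}x^{2/3}+Rx\big\}$$
*of the spectrum of $Z_{\rm free}$. The constant $C$ is universal.*

**Theorem A.2** (Hall and Heyde, 1980, Corollary 3.1). *If an array of real martingale differences $m_j$ satisfies $\sum_j\mathbb E_{j-1}m_j^2\to s^2$ in probability for a constant $s$, and $\sum_j\mathbb Em_j^4\to0$, then $\sum_jm_j$ converges in law to $\mathcal N(0,s^2)$.*

**Lemma A.1** (Bai and Silverstein, 2010, Lemma B.26, and direct expansion). *Let $\zeta$ be as in (A2). For every matrix $B$, we have $\mathbb E|\zeta^\top B\zeta-\operatorname{tr}B|^4\le C\|B\|_F^4$. For symmetric $B,B'$,*
$$\mathbb E(\zeta^\top B\zeta-\operatorname{tr}B)(\zeta^\top B'\zeta-\operatorname{tr}B')=2\operatorname{tr}BB'+\sum_a(\mathbb E\zeta_a^4-3)B_{aa}B'_{aa}.$$

**Lemma A.2** (Eaton, 1989, Chapter 7). *For $d\ge2r$, the upper left $r\times r$ block $J$ of a Haar orthogonal $d\times d$ matrix has density proportional to $\det(I-JJ^\top)^{(d-2r-1)/2}$ on $\{\|J\|<1\}$. As $d\to\infty$, $\sqrt d\,J$ converges in law to a matrix of independent standard normal variables.*

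### A.2 Proof of Lemma 4.1 (consistency of estimators)

(a) Let $j$ belong to sample $i$, and let $\bar x_{-j}$ be the mean of the other observations in that sample. Since $y_j=(\nu_i/n_i)(x_j-\bar x_{-j})$,
$$E_{jj}=\frac{\|x_j\|^2}{n_i}+\frac{\nu_i}{n_i}\big(2x_j^\top\bar x_{-j}-\|\bar x_{-j}\|^2\big).$$
Each term has a bounded second moment.

Let $V_i=\sum_{j\ne l}x_j^\top x_l$, with both indices in sample $i$. It has mean zero and variance $O(N^3)$. With sums over sample $i$,
$$\sum_jE_{jj}=\frac{V_i}{\nu_i},\qquad \operatorname{tr}S_i=\frac1{n_i}\sum_j\|x_j\|^2-\frac{V_i}{n_i\nu_i}.$$
These identities give the assertions about $\operatorname{tr}(WE)$ and $\operatorname{tr}(S_1-S_2)$.

Lemma A.1 gives $\mathbb E(\|x_j\|^2-\operatorname{tr}\Sigma_{(j)})^4\le CN^2$. The bound on the maximum follows from Markov's inequality and a union bound.

(b) Consider the U-statistic
$$\operatorname{tr}(WK_0)^2=\sum_{j\ne l}w_jw_l(x_j^\top x_l)^2 .$$
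Its mean is
$$\Big\|\sum_jw_j\Sigma_{(j)}\Big\|_F^2-\sum_jw_j^2\operatorname{tr}\Sigma_{(j)}^2=\|\Delta\|_F^2+O(1).$$
The linear terms of its Hoeffding decomposition are $2w_j(x_j^\top B_jx_j-\operatorname{tr}\Sigma_{(j)}B_j)$, where $B_j=\sum_{l\ne j}w_l\Sigma_{(l)}$ has bounded norm. Their total variance is $O(1)$. The degenerate terms also have total variance $O(1)$, because $\mathbb E(x_j^\top x_l)^4\le CN^2$.

Matrices of size $O(N)$ with independent centered entries and bounded fourth moments have expected norm $O(\sqrt N)$ (Latała, 2005). Hence $\|WK_0\|=O_{\mathbb P}(1)$. Since $\|WE\|_F=O_{\mathbb P}(N^{-1/2})$, adding $WE$ to $WK_0$ changes the trace of the square by $O_{\mathbb P}(1)$. Compression by $H$ is a perturbation of rank at most four and norm $O_{\mathbb P}(1)$, so it changes that trace by $O_{\mathbb P}(1)$ too. Thus $\operatorname{tr}A^2=\|\Delta\|_F^2+O_{\mathbb P}(1)$.

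The same calculation for sample $i$ alone gives $\|A_{ii}\|_F^2=\operatorname{tr}A_{ii}^2=\operatorname{tr}\Sigma_i^2+O_{\mathbb P}(1)$. This proves the assertion about $\hat\tau^2$.

Finally, the variables $N^{-1/2}(\|x_j\|^2-\operatorname{tr}\Sigma_{(j)})$ have bounded fourth moments, so their empirical variance in each sample is consistent. Replacing $\|x_j\|^2$ by $\hat D_{jj}$ changes these variables by $O_{\mathbb P}(N^{-1/2})$ in empirical $L^2$ norm. Hence $\hat\omega^2=\omega^2+o_{\mathbb P}(1)$. ∎
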